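\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\title{A counterexample to the fully nonlinear Yamabe conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A. Li and Y.Y. Li solved a fully nonlinear version of the Yamabe problem on locally conformally flat manifolds, and conjectured that it is solvable on every closed manifold. We show that the conjecture is false in every dimension $n\ge40$.
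\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n\ge3$, let
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)
\]
be its Schouten tensor, and let $\lambda(A_g)$ be the eigenvalues of $A_g$ with respect to $g$. The theorem of Yamabe, Trudinger, Aubin and Schoen says that if $R_g>0$, then a conformal change of metric puts $\lambda(A_g)$ on the hyperplane $\{\sum\lambda_i=1\}$. In the fully nonlinear problem the hyperplane is replaced by a convex hypersurface.

Let $V\subset\R^n$ be open, convex and symmetric, with nonempty smooth boundary. Assume that its inner unit normal $\mathbf n$ satisfies
\begin{equation}\label{V}
\mathbf n_i(\lambda)>0\quad(1\le i\le n),\qquad \mathbf n(\lambda)\cdot\lambda>0,\qquad\forall\ \lambda\in\partial V.
\end{equation}
Put $\Gamma(V)=\{s\lambda\mid s>0,\ \lambda\in V\}$. The following is Conjecture 1.1 of \cite{LL}.

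\begin{conj}[A. Li and Y.Y. Li]\label{conj}
If $\lambda(A_g)\in\Gamma(V)$ on $M$, then some smooth metric $\hat g$ conformal to $g$ satisfies $\lambda(A_{\hat g})\in\partial V$ on $M$.
\end{conj}

The main theorem of \cite{LL} proves this when $g$ is locally conformally flat; see also Guan and Wang \cite{GW}. For the equation $\sigma_k(\lambda(A_{\hat g}))=1$, the case $k=2$ was settled by Chang, Gursky and Yang \cite{CGY}, Ge and Wang \cite{GeW}, and Sheng, Trudinger and Wang \cite{STW}. The case $k\ge n/2$ was settled by Gursky and Viaclovsky \cite{GV}, Trudinger and Wang \cite{TW}, and Li and Nguyen \cite{LN1}.

Very recently, Chen, Gao and Wu \cite{CGW1} proved existence and compactness for $\sigma_k$ up to an explicit dimension $N(k)$; for $k=2$ see also \cite{DLWY}. For general $V$, Li and Nguyen \cite{LN2} proved the conjecture when $n\ge6$ and the Weyl tensor $W_g$ has no zero, and when $n\ge8$ and $|W_g|+|\nabla W_g|>0$.

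In high dimensions the set of solutions can be noncompact. This was shown by Brendle \cite{B} and Brendle and Marques \cite{BM} for $k=1$, by Deng, Lu and Wei \cite{DLW} for $k=2$, and by Chen, Gao and Wu \cite{CGW2} for all $k\ge2$. These examples leave the question of existence open. Our theorem answers it in the negative.

\begin{thm}\label{main}
Let $n\ge40$. There exist an open convex symmetric set $V\subset\R^n$, with real analytic boundary satisfying \eqref{V}, and a $C^\infty$ metric $g$ on $\Sp^n$ with $\lambda(A_g)\in\Gamma(V)$, such that no smooth metric $\hat g$ conformal to $g$ satisfies $\lambda(A_{\hat g})\in\partial V$ on $\Sp^n$.

The metric $g$ can be taken arbitrarily close to the round metric in $C^\infty$, and $\mathbf n$ arbitrarily close to $(1,\dots,1)/\sqrt n$, uniformly on $\partial V$.
\end{thm}

Let $\Gamma=\Gamma(V)$, and let $f$ be homogeneous of degree one and equal to $1$ on $\partial V$. By \cite[Appendix B]{LL}, we obtain the following form of the theorem.

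\medskip\noindent{\bf Theorem \ref{main}$'$.}
{\it Let $n\ge40$. There exist an open convex symmetric cone $\Gamma$ with $\{\min\lambda_i>0\}\subset\Gamma\subset\{\sum\lambda_i>0\}$, a concave symmetric function $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$, homogeneous of degree one, with $f_{\lambda_i}>0$ and $f|_{\partial\Gamma}=0$, and a smooth metric $g$ on $\Sp^n$ with $\lambda(A_g)\in\Gamma$, such that
\[
f(\lambda(A_{\hat g}))=1,\qquad\lambda(A_{\hat g})\in\Gamma,
\]
has no smooth solution $\hat g$ conformal to $g$.}

\begin{rem}
By \cite{LN2}, the equation is solvable for generic metrics near $g$. Thus a hypothesis such as theirs cannot simply be dropped.
\end{rem}

\begin{rem}
We do not claim that $40$ is the least possible dimension. Our $f$ is not $\sigma_k^{1/k}$, and the theorem does not decide the $\sigma_k$-Yamabe problem for $k\ge3$ and $n>N(k)$.
\end{rem}

We describe the proof. Near the round metric, a solution close to a standard bubble with center $\xi$ and scale $\eps$ corresponds to a zero of a vector field $X(\xi,\eps)$. For a variational equation $X$ is a gradient. For our equation it is a gradient only to leading order.

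We perturb the flat metric in a long tube whose cross section changes slowly. Along the axis we arrange a curve $\eps=\ell$ on which the $\eps$-component of $X$ is negative. We also arrange that, wherever the $\eps$-component vanishes, the axial component is positive below this curve and negative above it. The curve reaches $\eps=0$ at a point $o$, where the perturbation is smooth and vanishes to finite order. The zero which degree theory would otherwise provide escapes through $o$. A blow-up analysis then shows that there are no other solutions, in particular none with several bubbles.

Several ingredients come from earlier work. Reduction near the round sphere goes back to Ambrosetti and Malchiodi \cite{AM}. The idea that a polynomial perturbation can make the reduced energy decrease with $\eps$ in high dimensions is due to Brendle \cite{B}. Profiles depending on the distance to an axis, and the use of the odd part of the error to compute a translation component, also appear in \cite{CGW2}. Section \ref{s3} follows the scheme of Schoen \cite{S}, as developed in \cite{LZ,KMS}. Lemma \ref{weyl} is a linearized Kazdan--Warner identity for Lovelock's tensor \cite{Lo}; compare \cite{GO}.

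\section{The reduced vector field}\label{s2}

Throughout, $n\ge40$, and $u\approx v$ means $cu\le v\le Cu$. For a symmetric matrix $B$ and $0<a\le1$, set
\[
\Psi(B)=\sqrt{1+|B|^2}-1+\gamma\frac{\tr B^3}{1+|B|^2},\qquad\Psi_a(B)=a^{-2}\Psi(aB).
\]
We fix $\gamma>0$ so small that $\Psi$ is convex (see Appendix B) and
\begin{equation}\label{Psi}
\begin{gathered}
\Psi_a(B)\approx\min\{|B|^2,|B|/a\},\qquad|D\Psi_a(B)|\le C\min\{|B|,1/a\},\\
|D\Psi_a(B)-B|\le Ca|B|^2,\qquad B\cdot D\Psi_a(B)\le3\Psi_a(B).
\end{gathered}
\end{equation}
Our equation is
\begin{equation}\label{eq}
\tr A_{\hat g}=\frac n2+\psi(\mathring A_{\hat g}),\qquad\psi(B):=\eta^{3/2}\Psi_a(B/\eta),
\end{equation}
where $\mathring A$ is the trace-free part of $A$ and $\eta>0$ is small. The background metric will be conformal to $dx^2+\eta h$ on $\R^n\subset\Sp^n$.

Write $x=(x',s)\in\R^{n-1}\times\R$, $r=|x'|$ and $t=r^2$. For $p=(\xi,\eps)\in\R^n\times(0,\infty)$, with $\xi=(\xi',\xi_s)$, put
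\[
\varrho=(\eps^2+|x-\xi|^2)^{1/2},\quad P=2\eps/\varrho^2,\quad g_p=P^2dx^2,\quad dv_p=P^ndx.
\]
The first eigenfunctions of the round metric $g_p$ are
\[
z=(z_0,z_1,\dots,z_n)=\eps(\partial_\eps,\partial_\xi)\log P=\big(1-2\eps^2/\varrho^2,\ 2\eps(x-\xi)/\varrho^2\big).
\]
We write $z_s$ for $z_n$, and similarly for other vectors.

Let $A'(h)$, $\Gamma'(h)$ and $W'(h)$ be the linearized Schouten tensor, Christoffel symbols and Weyl tensor at $dx^2$, and let $\pi=\log P$. The derivative at $\eta=0$ of the Schouten endomorphism of $e^{2\eta w}P^2(dx^2+\eta h)$ is
\begin{equation}\label{S}
S_p(h,w)=P^{-2}\Big(A'(h)+\Gamma'(h)\cdot d\pi-2\varrho^{-2}h+\tfrac12h(d\pi,d\pi)I\Big)-\nabla^2_{g_p}w-wI.
\end{equation}
Choose $w$ with $\tr S_p(h,w)=0$, and denote the resulting tensor by $\A_p(h)$. Let $k$ be the transverse traceless part of $P^2h$ on $(\Sp^n,g_p)$. The standard decomposition of symmetric tensors \cite[Ch.~4]{Be} shows that such a $w$ exists, and that
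\[
\A_p(h)=\tfrac1{2(n-2)}(\nabla^*\nabla+2)k.
\]
Thus, on the sphere, $\A_p$ is obtained from $h$ by a pseudodifferential operator of order two, and $W'$ is obtained from $\A_p$ by one of order zero. Define
\[
X(p)=\int\Psi_a(\A_p(h))\,z\,dv_p,\qquad E[\rho](p)=\frac1{8(n-2)(n-3)(n-4)}\int_{\R^n}\rho\,P^{n-4}dx.
\]

\begin{lem}\label{weyl}
If $\A_p(h)\in L^2(dv_p)$, then $\frac12\int|\A_p(h)|^2z\,dv_p=\eps(\partial_\eps,\partial_\xi)E[|W'(h)|^2]$.
\end{lem}

\begin{proof}
By density we may assume that $k$ is smooth. The tensor $Rm-\frac12g\wedge g$ vanishes at $g_p$. Hence its linearization $\mathcal R=W'+\A_p\wedge g_p$ satisfies the second Bianchi identity. Therefore the symmetric tensor $\delta^{iabcd}_{jefgh}\mathcal R^{ef}_{ab}\mathcal R^{gh}_{cd}$ is divergence free. Its trace is a nonzero multiple of
\[
|W'|_{g_p}^2-4(n-2)(n-3)|\A_p|^2 .
\]
Pair it with $\nabla^2z=-zg_p$ and integrate. Since $|W'|_{g_p}=P^{-2}|W'(h)|$, the lemma follows.
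\end{proof}

A \emph{weight} is a positive function $\omega(\varrho)$ such that $\varrho^{1/2}\omega$ is nondecreasing and $\varrho^{3-n}\omega$ is nonincreasing. We always put $\Omega=(\varrho/\eps)^2\omega$, with matching decorations. We write $u=O_k(\omega)$ if, for every $x$, the $C^k$ norm of $u$ on $B(x,\varrho(x)/4)$, rescaled to the unit ball, is at most $C\omega(x)$. Half-integer $k$ denotes a H\"older norm. In estimating integrals, $dv_p$ may be replaced by $(\eps/\varrho)^nd\varrho/\varrho$.

\begin{lem}\label{weight}
Suppose $w=O_1(\varrho^{n-3})$, $w(\xi)=0$, $\nabla w(\xi)=0$ and $(\Delta_{g_p}+n)w=O_{1/2}(\Omega)$. Then $\varrho\nabla w=O_{3/2}(\omega)$, with a constant independent of the first bound. The same holds with $L^{2n}$ and $W^{1,2n}$ in place of $C^{1/2}$ and $C^{3/2}$.
\end{lem}

\begin{proof}
On the sphere, $\eps/\varrho$ is comparable to the distance from $\infty$. The growth bounds imply that the equation $(\Delta_{g_p}+n)w=f$ holds across $\infty$. Hence $w=Gf+\sum c_iz_i$, where the Green function satisfies $|G|\le C\,\mathrm{dist}^{2-n}$ and $|\nabla G|\le C\,\mathrm{dist}^{1-n}$. The growth exponents of $\omega$ lie in a compact subset of $(-1,n-2)$, so $\varrho|\nabla Gf|\le C\omega$. The normalization at $\xi$ gives $|c_i|\le C\omega(\eps)$. Interior estimates finish the proof.
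\end{proof}

Consequently $\A_p(h)$ and $X$ are defined whenever $h=O_4(\omega)$, and
\begin{equation}\label{Abound}
|\A_p(h)|\le C\Omega .
\end{equation}
In the coordinates $y=(x-\xi)/\eps$, differentiating with respect to $p$ replaces $h$ by $\partial_{y_i}h$ or $y\cdot\nabla_yh$. So $\eps\nabla_p\A_p$ also satisfies \eqref{Abound}. By the uniqueness of $w$, these tensors converge locally uniformly when $h$ converges locally under a common weight.

The same is true in blow-down limits, where $P$ is replaced by the flat factor $|x|^{-2}$. There a solution $w$ bounded by a sum of powers $|x|^e$, $1\le e\le n-3$, is unique, by inversion and Liouville's theorem.

\begin{lem}\label{mono}
Let $\rho\ge0$, and assume that $0<E=E[\rho]<\infty$.
\begin{itemize}
\item[(i)] Let $\rho=\rho(s,r)$. Along the curve $|\xi'|=R\tanh u$, $\eps=R/\cosh u$, $u\ge0$, with $\xi_s$ and $R$ fixed, we have $\partial_uE\le-\frac{n-4}{n-2}E\tanh u$. In particular, $\partial_{\xi'}E=0$ and $\partial_\eps E\le0$ imply $\xi'=0$.
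\item[(ii)] If $\rho$ depends only on two Cartesian coordinates, then $\eps\partial_\eps E\ge2E$.
\item[(iii)] If $\rho=t^jf(s)$ with $j\le10$, and $\xi'=0$, then $\partial_\eps E>0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $s$ and $r$. On the sphere $\{|x'|=r\}$ we have $(rP)^{-1}=Q:=c\cosh u-\theta\sinh u$. Here $c\ge1$, and $\theta$ is the cosine of the angle between $x'$ and $\xi'$. Note that $\partial_uQ=Q\tanh u-\theta/\cosh u$, and that $\int\theta F(\theta)=\frac1{n-2}\int(1-\theta^2)F'(\theta)$ on $\Sp^{n-2}$. Hence
\[
\partial_u\int Q^{4-n}=-(n-4)\tanh u\int Q^{4-n}\Big(1-\frac{n-3}{n-2}\cdot\frac{1-\theta^2}{Q^2}\Big).
\]
Now use $Q^2\ge1-\theta^2$.

For (ii) and (iii), integrate out the remaining variables. The kernels become $c\,\eps^2(1+|x-\xi|^2/\eps^2)^{-e}$ and $c\,\eps^{3+2j}(1+|s-\xi_s|^2/\eps^2)^{-e}$, respectively, with $e>0$.
\end{proof}

We call a nonzero polynomial tensor $W_\infty$ on $\R^n$ \emph{balanced} if $E=E[|W_\infty|^2]$ is finite, and $\partial_\xi E=0$ and $\partial_\eps E\le0$ at $p=(0,1)$.

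\section{Blow-up analysis}\label{s3}

Fix $a$. Let $h=h_\eta$ depend smoothly on $\eta\ge0$, be supported in a fixed compact set, and vanish at a point $o$. Assume $W'(h_0)\not\equiv0$. Let $g_\eta=dx^2+\eta h_\eta$. Suppose that $\hat g=e^{2U}g_\eta$ are smooth metrics on $\Sp^n$ which solve \eqref{eq} for a sequence $\eta\to0$. We omit the index and pass to subsequences freely.

We work either in the given chart or in its inversion at $o$. In the latter, the conformal class again has the form $dx^2+\eta h$, with $h$ smooth and $\nabla^ih=O(|x|^{-1-i})$.

\begin{lem}\label{local}
Suppose that, in rescaled coordinates, $U\le C$ on $B_2$ and the background metrics tend to $dx^2$ in $C^4$. Then $\nabla U$ is bounded in $C^{3/2}(B_1)$.
\end{lem}

\begin{proof}
The Lipschitz constant of $\psi$ is $O(\eta^{1/2})$. So \eqref{eq} is a small Lipschitz perturbation of the Yamabe equation. Once $\nabla U$ is locally bounded, $W^{2,q}$ and Schauder estimates apply, by absorption of the perturbation.

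If $\nabla U$ were not locally bounded, we could rescale at a maximum of $(2-|x|)|\nabla U|$. The limit would be a nonconstant entire solution of $\Delta U+\frac{n-2}2|\nabla U|^2=0$. Then $e^{(n-2)U/2}$ would be a nonconstant positive harmonic function, which is impossible.
\end{proof}

Given $p$, put $v=U-\log P$, $w=v/\eta$ and $\hat\A=\eta^{-1}\mathring A_{\hat g}$. A \emph{bubble} is a sequence $p$, with $\xi$ bounded and $\eps\to0$, such that $v\to0$ uniformly on $\{\varrho\le C\eps\}$ for every $C$.

By Caffarelli, Gidas and Spruck \cite{CGS}, every conformally flat metric $e^{2U}dx^2$ on $\R^n$ with scalar curvature $n(n-1)$ is some $g_p$. So Lemma \ref{local} produces a bubble at each of the maximum points used below. After moving $p$ by $o(\eps)$, we always assume $v(\xi)=0$ and $\nabla v(\xi)=0$.

\begin{lem}\label{exp}
There is $\nu>0$ with the following property. Let $|v|\le2\nu$ in $B_R(\xi)$, where $R/\eps\to\infty$ or $R=\infty$. Let $h=O_4(\omega)$ and $\bar\omega=\omega+\eta^{-1}(\varrho/R)^{n-3}$. Then, in $B_{R/4}(\xi)$,
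\[
\varrho\nabla w=O_{3/2}(\bar\omega),\qquad|\hat\A|\le C\bar\Omega,\qquad|\hat\A-S_p(h,w)|\le C(\eta^{1/2}+\|v\|)\bar\Omega,
\]
where $\|v\|\le C\nu$ is the rescaled local $C^2$ norm of $v$.
\end{lem}

\begin{proof}
By Lemma \ref{local} and Schauder estimates, $v=O_{5/2}(\nu)$ in $B_{R/2}(\xi)$. Equation \eqref{eq} reads
\[
(\Delta_{g_p}+n)v=\eta\tr S_p(h,0)+\mathcal N,
\]
where $\mathcal N$ consists of the term $\psi$ and of terms at least quadratic in $(v,\eta h)$. In rescaled local norms,
\[
\|\mathcal N\|_{1/2}\le C\nu\big[(\varrho/\eps)^2(\|\varrho\nabla v\|_{3/2}+\eta\|h\|_{5/2})+|v|\big].
\]
Cut $v$ off between the radii $R/4$ and $R/2$, apply Lemma \ref{weight}, and absorb $\mathcal N$. The other two bounds follow from the conformal change formula.
\end{proof}

Let $Y_0=(x-\xi)\cdot\nabla$ and $Y_i=\eps\partial_i$, and define $\hat z_i=-\frac1n\operatorname{div}_{\hat g}Y_i$. Then $\hat z_i=z_i-Y_iv+O(\eta|Y_ih|)$, where $Y_i$ acts on the components of $h$. By the Bianchi identity, $\mathring A_{\hat g}-\frac{n-1}n\psi\hat g$ is divergence free. So for a ball $B$, or for $B=\Sp^n$,
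\begin{equation}\label{KW}
\int_B\Psi_a(\hat\A)\hat z_i\,dv_{\hat g}=O(\eta^{1/2})\int_B|\hat\A||Y_ih|\,dv_{\hat g}+\frac{\eta^{-3/2}}{n-1}\int_{\partial B}\Big(\mathring A_{\hat g}-\frac{n-1}n\psi\hat g\Big)(Y_i,\mathbf n).
\end{equation}

\medskip\noindent{\bf Normal form at a bubble.} Consider symmetric matrix polynomials of degree at most $n-4$. By the linearized Weyl--Schouten theorem, the kernel of $W'$ on this space consists of the tensors $L_Ydx^2+u\,dx^2$. It contains everything of degree at most one. Fix a graded complement of the kernel.

By the implicit function theorem, we can arrange that the Taylor polynomial $\sum_{e=2}^{n-4}H_e$ of $h$ at $\xi$ lies in this complement. This takes a diffeomorphism and a conformal change, both $O(\eta)$ in every $C^k$ and trivial outside $B_1(\xi)$. Renormalize $p$ as before. Then
\begin{equation}\label{om}
h=O_4(\omega),\qquad\omega=\sum|H_e|\varrho^e+\varrho^{n-3},\qquad\mu:=\omega(\eps).
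\end{equation}
With $\W=\eta^{-1}W_{g_\eta}$, we have
\begin{equation}\label{Wmu}
\eps^{i+2}|\nabla^i\W(\xi)|\le C\mu\qquad(i\le10).
\end{equation}
Let $R\in(0,\infty]$ be the largest radius such that $|v|\le\nu$ in $B_R(\xi)$, and put
\[
m=\eta^{-3/2}(\eps/R)^{n-2},\qquad u=e^{(n-2)U/2}.
\]

\begin{lem}\label{neigh}
Suppose $R<\infty$. Then
\[
\tilde u(x):=(R^2/2\eps)^{(n-2)/2}u(\xi+Rx)\to|x|^{2-n}+\Hh\quad\text{in }C^2_{loc}(B_1\setminus\{0\}),
\]
where $\Hh\ge0$ is harmonic in $B_1$. There are points $x_*$ such that $\varrho_*=|x_*-\xi|$ and $\eps_*=e^{-U(x_*)}$ satisfy
\begin{equation}\label{int}
\varrho_*\ge R/4,\qquad\eps_*R^2\le C\eps\varrho_*^2.
\end{equation}
The second inequality also holds at the center of any bubble with $\varrho_*\ge R/4$ and $\eps_*\le\varrho_*$. If $\Hh(0)=0$, then we may take $\varrho_*\le4R$ and $\eps_*=o(\eps)$.
\end{lem}

\begin{proof}
Lemma \ref{exp}, with the weight $\min\{\varrho,\varrho^{-1/2}\}$, gives $|v|\le C\eta+C(\varrho/R)^{n-3}$. Together with Lemma \ref{local}, this gives the convergence and the regularity of $\Hh$ at $0$.

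The Green function of the conformal Laplacian is $(1+o(1))c_n|x-y|^{2-n}$, uniformly, and $\psi\ge0$. Keeping only the contribution of the bubble in Green's formula gives $v\ge-o(1)$ everywhere. Hence $\Hh\ge0$, and $v=\nu$ somewhere on $\partial B_R(\xi)$.

Suppose that $\varrho e^U\to0$ uniformly outside $B_{R/2}(\xi)$. By Lemma \ref{local}, $|\Delta u|\le o(1)u/\varrho^2$ outside $B_{2R/3}(\xi)$. Comparison with $|x-\xi|^{-1}$ gives $\tilde u\le C/|x|$ for $|x|\ge3/4$. Then $\Hh$ is entire and tends to zero at infinity, so $\Hh\equiv0$. This contradicts $v=\nu$.

Hence $\varrho e^U\ge c$ at some point $x_1$ outside $B_{R/2}(\xi)$. Let $x_*$ maximize $(\varrho(x_1)/4-|x-x_1|)e^U$. Then $e^U\le2/\eps_*$ on $B(x_*,c\eps_*)$. By Lemma \ref{local}, the integral of $u^{(n+2)/(n-2)}$ over this ball is at least $c\,\eps_*^{(n-2)/2}$. The same is true at the center of a bubble. Adding this contribution in Green's formula, we obtain
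\[
\Hh(0)\ge c\limsup\big(\eps_*R^2/\eps\varrho_*^2\big)^{(n-2)/2}.
\]
This proves \eqref{int}.

Finally, suppose $\Hh(0)=0$. If $\varrho e^U\to0$ on $B_{2R}\setminus B_{R/2}$, then the convergence would extend to $B_2\setminus\{0\}$ with $\Hh\equiv0$, again contradicting $v=\nu$. So $x_1$ can be chosen in this annulus, and the last display gives $\eps_*=o(\eps)$.
\end{proof}

\begin{prop}\label{blow}
\emph{(a)} Let $p$ be a bubble. Assume that $R=\infty$, or $\Hh(0)>0$, or $m=o(\mu^2)$. Then $m+\eps^{n-2}\le C\mu^2$, and $\mu^{-1}\eps^2\W(\xi+\eps y)$ converges locally smoothly to a balanced polynomial.

\emph{(b)} Let $h_j$ be compactly supported and bounded in $C^{2n}(\R^n)$, and let $a_j\le1$. Let $p_j$ be zeros of the corresponding fields $X$, with $\eps_j\to0$. Assume that $h_j(\xi_j+\cdot)\to h$ locally, where $W'(h)$ vanishes on an open set but not identically. Then the conclusion of \emph{(a)} holds with $m=0$ and $\W=W'(h_j)$.
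\end{prop}

\begin{proof}
(a) Let $B=B_{R/8}(\xi)$ and $\M=m+\int_B\Psi_a(\hat\A)\,dv_{\hat g}$.

\medskip\noindent{\bf Claim.} $\M\ge c\,\eps^{n-2}$.

\medskip
Suppose not. Then $R\to\infty$ and $\eta^{-1}R^{3-n}\to0$. By Lemma \ref{exp}, $w$ converges away from $\lim\xi$. Also $\eps^2\hat\A$ converges there to a multiple of the linearized Schouten tensor of $e^{2\eta w}|x-\xi|^{-4}(dx^2+\eta h)$. By \eqref{Psi}, this limit vanishes. So we have a linearized Ricci-flat perturbation of a flat metric. Its Weyl tensor is harmonic, hence analytic. But $W'(h_0)$ vanishes on an open set and not identically. The claim follows.

\medskip
We next evaluate \eqref{KW}. Since $|Y_ih|\le C\min\{1,\omega\}$, we have $|\hat\A||Y_ih|\le C\Psi_a(\hat\A)+C\min\{1,\omega\}^2$. Also
\[
\int\min\{1,\omega\}^2dv_p\le C(\mu^2+\eps^{n-1}).
\]
So the first term on the right of \eqref{KW} is $o(\M+\mu^2)$.

The boundary term is $o(m)$ for $i\ge1$. For $i=0$ it is $m$ times a quantity converging to a positive multiple of
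\[
\int_{|x|=1/8}\Big(-\frac2{n-2}\tilde u\nabla^2\tilde u+\frac{2n}{(n-2)^2}d\tilde u\otimes d\tilde u\Big)^{\!\circ}(x,\mathbf n),\qquad\tilde u=|x|^{2-n}+\Hh.
\]
This integral does not depend on the radius. Shrinking the radius gives the value $-2(n-1)|\Sp^{n-1}|\Hh(0)$. Thus, with $e_0=(1,0,\dots,0)$,
\begin{equation}\label{bal}
\int_B\Psi_a(\hat\A)\hat z\,dv_{\hat g}+c\,m\,\Hh(0)e_0=o(\M+\mu^2).
\end{equation}

We have $\eta^{-1}(\eps/R)^{n-3}=o(m^{2/3})$. Hence $|\hat\A|\le C\mu+o(m^{2/3})$ on bounded sets of $y$. Suppose that $\mu^2=o(\M)$. Since $\Psi_a(B)\le C\min\{|B|^2,|B|^{3/2}\}$, bounded sets of $y$ then contribute $o(\M)$ to \eqref{bal}. For large $|y|$ we have $\hat z_0\ge1/2$. So, under any of the three assumptions, the first component of the left side of \eqref{bal} is at least $c\M$. This is a contradiction. Therefore $\M\le C\mu^2$.

It follows that $h/\mu$ converges, in the variable $y$, to a polynomial $H$ with $W'(H)\ne0$. Also $w/\mu\to w_\infty=O_2((1+|y|)^{n-4})$, and $\hat\A/\mu\to\A_\infty=S_{(0,1)}(H,w_\infty)$. The pair $(H,w_\infty)$ defines a $W^{2,q}$ tensor on the sphere for some $q>1$. So $\A_\infty=\A_{(0,1)}(H)$ holds across $\infty$. By Fatou's lemma $\A_\infty\in L^2$, and hence $W'(H)\in L^2$ on the sphere.

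Since $|\hat z_i|\le C\eps/\varrho$ for $i\ge1$, \eqref{bal} gives
\[
\tfrac12\int|\A_\infty|^2z\,dv+m_\infty e_0=0,\qquad m_\infty\ge0.
\]
By Lemma \ref{weyl}, $W'(H)$ is balanced.

(b) Obtain the normal form by subtracting a cut-off tensor $L_Ydx^2+u\,dx^2$. This changes neither $\A_p$ nor $W'$. Now repeat the proof with $R=\infty$, using Lemma \ref{weight} in place of Lemma \ref{exp}, and $X=0$ in place of \eqref{bal}. Only two properties of $\Psi_a$ are used: $c\min\{|B|^2,|B|\}\le\Psi_a\le C|B|^2$, and $\Psi_a=\frac12|B|^2+O(|B|^3)$. Both are uniform in $a$.
\end{proof}

\section{Construction of the metric}\label{s4}

\subsection{The rotationally symmetric part}

For $\Phi=\Phi(s,t)>0$, the metric $\Phi^2ds^2+dx'^2$ is conformal to the product of the unit sphere $\Sp^{n-2}$ with the surface $(\Phi^2ds^2+dr^2)/r^2$. This surface has curvature $-1-4t^2\Phi_{tt}/\Phi$. Hence, in an orthonormal frame, the Weyl tensor is
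\begin{equation}\label{static}
\Phi^{-1}t\,\Phi_{tt}\,\mathbb W,
\end{equation}
where $\mathbb W$ has constant nonzero norm and depends only on $x'/r$.

For a profile $\phi(t)$, let $E_\phi=E[|W'(2\phi\,ds^2)|^2]$. On the axis $\xi'=0$,
\begin{equation}\label{axis}
E_\phi(\eps)=c\,\eps^{n-4}\int_0^\infty(t\phi'')^2\,t^{(n-3)/2}(\eps^2+t)^{9/2-n}dt .
\end{equation}
In Appendix A we find distinct $t_1,\dots,t_4>0$ such that the polynomial $\Pi=O(t^2)$ with $\Pi''=\prod(t-t_i)$ satisfies
\begin{equation}\label{Pi}
E_\Pi'(1)<0 .
\end{equation}

Let $d$ be the multiple of $4$ with $n-7\le d\le n-4$. Let $N=13(d+2)/2$, which is odd. Let $K$ be the integer for which
\[
j_0:=\tfrac{13}4nd-12N-4K\in\{1,2,3,4\}.
\]
Then $2K\ge N>n$. For $\tau<0$ put
\[
\sigma=-\tau,\qquad b=\sigma^{13/2},\qquad\ell=\sigma^{N/2},\qquad\text{so that }\ \ell^2=b^{d+2}.
\]
For $\tau\ge0$ put $\ell=0$. Let
\[
\alpha(\tau)=\tau^{2K}(a+\tau^{4K})^{-1/2},\qquad\Lambda=\alpha\ell^{12}.
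\]
Then
\begin{equation}\label{Lam}
\Lambda^{-2}=\ell^{-24}+a\,\sigma^{j_0}(b/\ell)^n .
\end{equation}
In particular $\Lambda\ge c\,\ell^{n/2}$. For fixed $a$, as $\sigma\to0$, we also have
\begin{equation}\label{exps}
\Lambda^2\ell/\sigma=o\big(\sigma^{1/2}(\ell/b)^{n+1}\big),\qquad\Lambda^2=o\big((\ell/\sigma)^{n-2}\big).
\end{equation}
The first relation holds because $j_0+1<6$. The second holds because $\frac{13}2(n-d-2)+j_0\le36.5<n-2$.

Let $\Pi_\tau=O(t^2)$ satisfy $\Pi_\tau''=\prod(t+t_i\tau^N)$. For $\tau<0$ we have $\Pi_\tau(t)=\ell^{12}\Pi(t/\ell^2)$. For $\tau\ge0$ the coefficients of $\Pi_\tau$ are nonnegative. Fix a cut-off function $\chi_0$, equal to $1$ on $[0,1]$, and set
\[
\tilde\phi_\tau=\chi_0(t)\big(\alpha\Pi_\tau(t)+t^{d/2}+\tau^{40}t^{d/2-3}\big).
\]

In this paragraph we replace $\alpha$ by $1$, which is its limit as $a\to0$ when $\tau\ne0$. By \eqref{axis} and \eqref{Pi}, there is $\tau_0\in(0,1)$ such that $E'_{\tilde\phi_\tau}(\ell)<0$ for $-\tau_0\le\tau<0$. Let $\ell_0=\ell(-\tau_0)$, and choose $\phi_*\ne0$ supported in $(0,\ell_0^2/2)$. By \eqref{axis},
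\begin{equation}\label{start}
E'_{\phi_*}(\eps)<0\qquad\forall\ \eps\ge\ell_0.
\end{equation}
Choose the sign of $\phi_*$ so that the quadratic form $\phi\mapsto E_\phi'(\ell_0)$ is negative on the segment from $\phi_*$ to $\tilde\phi_{-\tau_0}$. Then perturb $\phi_*$ slightly near $0$, so that $\phi_*''(0)>0$.

For $|\tau|\le\tau_0$, define $\phi_\tau=(1-\vartheta(\tau))\phi_*+\vartheta(\tau)\tilde\phi_\tau$. Here $\vartheta$ increases smoothly from $0$ to $1$ in a short interval beginning at $-\tau_0$. If this interval is short enough, then, still with $\alpha$ replaced by $1$,
\begin{equation}\label{barrier}
E'_{\phi_\tau}(\ell(\tau))<0\qquad(-\tau_0\le\tau<0).
\end{equation}

\subsection{The non-symmetric part}

On $\R^{n-1}$, let $\zeta_1=x_1+ix_2$, $\zeta_2=x_3+ix_4$ and $\varsigma=|\zeta_1|^2+|\zeta_2|^2$. Define
\begin{align*}
T&=x_5x_7\operatorname{Re}(\zeta_1d\zeta_2-\zeta_2d\zeta_1)^2,\\
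\theta&=(x_5^2-x_6^2)\sum_{i\le4}x_idx_i+x_5(4x_6^2-\varsigma)dx_5+x_6(\varsigma-4x_5^2)dx_6 .
\end{align*}
Both have harmonic components, are divergence free, annihilate $x'$, and are invariant under $x'\mapsto-x'$. Moreover $\tr T=0$. The matrix $\Sigma=\operatorname{Sym}\nabla\theta$ equals $(x_5^2-x_6^2)I$ on the first four coordinates. Hence
\begin{equation}\label{TS}
\tr(T\Sigma)=0,\qquad\tr(T^2\Sigma)=(x_5^2-x_6^2)|T|^2.
\end{equation}

Fix a small $r_0>0$, independent of $a$. Let $\chi_1(r)\ge0$ be a cut-off function, equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. Put
\[
h^T=\chi_1r^{d-4}T,\qquad h^\theta=-\beta(r)r^{-3}(ds\otimes\theta+\theta\otimes ds).
\]
We call a smooth family $\beta_\tau$, $|\tau|\le\tau_0$, \emph{admissible} if it is supported in $[0,r_0)$, if $r^{3-d}\beta_\tau$ is smooth in $(\tau,t)$, and if, for some constant $\mathsf c>0$,
\begin{equation}\label{beta}
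\beta_\tau=\chi_1\big(\mathsf c\,\tau^{20}r^{d-3}+\tau^7r^{d-1}-r^{d+1}\big)\qquad\text{near }\tau=0.
\end{equation}
For $\kappa,\delta\in(0,1]$, we define the \emph{frozen} tensors
\[
h^{(\tau)}=2\phi_\tau ds^2+\kappa h^T+\delta h^{\theta},\qquad\text{with }\beta=\beta_\tau .
\]
They do not depend on $s$.

\begin{lem}\label{drift}
For a frozen tensor and $\xi'=0$, we have $X_s=0$ when $\delta=0$, and
\[
\partial_\delta X_s|_{\delta=0}=\int\beta(r)\mathcal K(r,\eps)\,dr .
\]
Here $\mathcal K\ge0$ does not depend on $\beta$, and $\mathcal K>0$ for $0<r\le r_0/2$.
\end{lem}

\begin{proof}
The first statement follows by reflection in $s$. Let $\mathcal T$ be the tangent space of the spheres $\{s,r=\text{const}\}$. By symmetry, $\A^0=\A_p(2\phi_\tau ds^2)$ preserves $\mathcal T$ and is scalar on it, and $|\A^0|$ depends only on $(s,r)$.

The tensors $h^T$ and $h^\theta$ are trace free, are divergence free, and annihilate $x'$. For such tensors \eqref{S} gives
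\[
P^2S_p(h,0)=-\frac{\Delta h}{2(n-2)}+\frac{r\partial_rh}{\varrho^2}+\partial_s\pi\,\operatorname{Sym}\nabla\big(h(\partial_s,\cdot)\big).
\]
This is trace free, so we may take $w=0$. Thus $\A_p(\kappa h^T)=\lambda T$, with $\lambda=\lambda(s,r)$. For $r\le r_0/2$,
\begin{equation}\label{lam}
\lambda=-\kappa P^{-2}r^{d-6}\Big(c_1-d\,\frac{r^2}{\varrho^2}\Big),\qquad c_1=\frac{(d-4)(d+n+1)}{2(n-2)}.
\end{equation}
The tensor $\A_p(h^\theta)$ has zero $\mathcal T^\perp\times\mathcal T^\perp$ block. Its $\mathcal T\times\mathcal T$ block is $P^{-2}\eps^{-1}z_s\beta r^{-3}\Sigma$, which is trace free.

Let $B=\A^0+\lambda T$. Then $D\Psi_a(B)$ is a multiple of $B$ plus $3\gamma aB^2/(1+a^2|B|^2)$. By \eqref{TS},
\begin{equation}\label{ker}
\partial_\delta X_s|_{\delta=0}=\int\frac{3\gamma a\,\lambda^2|T|^2\,(x_5^2-x_6^2)}{1+a^2|\A^0|^2+a^2\lambda^2|T|^2}\,\frac{\beta}{\eps r^3}\,z_s^2P^{n-2}dx .
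\end{equation}
Now $|T|^2$ equals $x_5^2$ times a function independent of $x_5$ and $x_6$. So the fraction has the form $F(x_5^2)(x_5^2-x_6^2)$, with $F$ increasing. Symmetrizing under $x_5\leftrightarrow x_6$ proves the lemma.
\end{proof}

\subsection{The metric}

Let $\chi(s)=e^{-1/s}$ for $s>0$, and $\chi(s)=0$ otherwise. For $L$ large, put
\[
\tau(s)=\tau_0\Big(\frac{2\log(1+s)}{\log(1+L)}-1\Big),\qquad\bar\chi(s)=\chi(s)\chi(L-s).
\]
Define $\phi=\bar\chi\phi_{\tau(s)}$ and $h^1=\bar\chi^2(\kappa h^T+\delta h^\theta)$, with $\beta=\beta_{\tau(s)}$. Finally, let
\begin{equation}\label{metric}
g_\eta=(1+\eta\phi)^2ds^2+dx'^2+\eta h^1=dx^2+\eta h_\eta,\qquad h_0=2\phi\,ds^2+h^1.
\end{equation}
The tensor $h_\eta$ is smooth and is supported in a tube $[0,L]\times\{r\le C\}$. It vanishes at the point $o$ of the axis where $\tau=0$.

The parameters are chosen in the order $\kappa,a,\beta,\delta,L,\eta$. We always take $\delta$ so small, and then $L$ so large, that the following hold:
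\begin{itemize}
\item $h_0$ is bounded in $C^{2n}$, independently of the parameters, and $h^1=O(\kappa)$ in $C^{2n}$;
\item $|\tau'|\le a$, and the $s$-derivatives of $h^{(\tau(s))}$ are at most a small multiple of $(1+s)^{-1}$, where the multiple is as small as we wish;
\item for $i\le12$,
\begin{equation}\label{dom}
|\nabla^ih^1|\le C\kappa\bar\chi\,r^{-i}\omega_*,\qquad\omega_*:=r^d+\tau^{40}r^{d-6}.
\end{equation}
\end{itemize}
The bound \eqref{dom} is possible because $\tau^{20}r^{d-3}\le\omega_*$, $|\tau|^7r^{d-1}\le\omega_*$ and $|\partial_s^i(\bar\chi^2)|\le C\bar\chi$.

Let $\W$ denote either $W'(h_0)$ or $\eta^{-1}W_{g_\eta}$, and let $\Phi=1$ or $\Phi=1+\eta\phi$ accordingly. By \eqref{static} and \eqref{dom},
\begin{equation}\label{Wsplit}
\W=\Phi^{-1}t\phi_{tt}\mathbb W+\W^1,\qquad|\nabla^i\W^1|\le C\kappa\bar\chi\,r^{-2-i}\omega_*\quad(i\le10).
\end{equation}

\begin{prop}\label{nozero}
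The parameters $\kappa,a,\beta,\delta,L$ can be chosen so that the field $X$ of $h_0$ has no zero.
\end{prop}

This is proved in Section \ref{s5}. We first study the small scales. From now on, $\sigma,b,\ell,\Lambda$ are evaluated at $\tau(\xi_s)$ unless otherwise stated.

\begin{lem}\label{class}
Let $\kappa$ be sufficiently small. Suppose that $\eps\to0$, that $\mu^2\ge c\,\eps^{n-2}$, and that $\mu^{-1}\eps^2\W(\xi+\eps y)$ converges locally smoothly to a balanced polynomial $W_\infty$. The parameters may vary along the sequence. Then $\mu\approx\Lambda$ and
\begin{equation}\label{leak}
\tau(\xi_s)<0,\qquad\sigma\to0,\qquad\xi'/\eps\to0,\qquad\eps/\ell\to\zeta\in(0,\infty).
\end{equation}
\end{lem}

\begin{proof}
{\bf Case 1.} $|\xi'|/\eps\to\infty$.

If $r_0$ is small, then $t\phi_{tt}\ge c\bar\chi r^{-2}\omega_*$ for $r\le r_0$, except in the zone
\[
\tau<0,\qquad r\le r_0,\qquad\tfrac14\min t_i\le t/\ell^2\le4\max t_i .
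\]
In and near this zone, $\ell\le Cr_0$ and $\omega_*\le C\ell^{d-6}\ll\Lambda$. The zeros of $\Pi''$ are simple, so
\[
|\W|+\ell|\nabla\W|\ge c\Lambda\ell^{-2},\qquad|\nabla^2\W|\le C\Lambda\ell^{-4}.
\]
If $\xi$ is in or near the zone, then $\eps=o(\ell)$, and $W_\infty$ is affine. Then $E(0,\eps)=c\eps^4+c'\eps^6$ with $c,c'\ge0$, so $W_\infty$ is not balanced.

Otherwise, by \eqref{Wsplit}, $|\W|^2$ equals $1+O(\kappa)$ times a function of $(s,r)$. So $|W_\infty|^2$ equals $1+O(\kappa)$ times a function of two Cartesian coordinates. Lemma \ref{mono}(ii) gives $\partial_\eps E>0$ for small $\kappa$. Thus Case 1 does not occur.

\medskip\noindent{\bf Case 2.} $|\xi'|/\eps$ is bounded.

The terms bounded by $\omega_*$ contribute $O(\eps^{d-6})=o(\mu)$. So $|W_\infty|^2$ is rotationally symmetric about the limiting axis, and Lemma \ref{mono}(i) gives $\xi'/\eps\to0$.

If $\tau(\xi_s)\not\to0$, then $|W_\infty|^2=t^2f(s)$. If $|\tau(\xi_s)|\le C\eps$, then $|W_\infty|^2=t^{10}f(s)$. In the remaining case, $\alpha$ and $\tau^N$ are asymptotically constant on bounded sets of $y$. Then $|W_\infty|$ is a multiple of $t$, of $t^5$, of $t\,\Pi''(-\zeta^2t)$, or of $t|\Pi''(\zeta^2t)|$. The polynomial $\Pi''(-\zeta^2t)$ has positive coefficients. So Lemma \ref{mono}(iii) excludes everything except the last possibility, which is \eqref{leak}, with $\mu\approx\Lambda$.
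\end{proof}

The next lemma concerns three situations.
\begin{itemize}
\item[(F)] $X$ is the field of the frozen tensor $h^{(\tau)}$, with $\sigma=-\tau$.
\item[(L)] $X$ is the field of $h_0$, and $L$ may vary along the sequence.
\item[(N)] All parameters except $\eta$ are fixed, $\hat g$ is a sequence as in Section \ref{s3}, $|v|\le2\nu$ on $\R^n$ in the given chart, and $X$ stands for $\int\Psi_a(\hat\A)\hat z\,dv_{\hat g}$.
\end{itemize}

\begin{lem}\label{small}
Assume \eqref{leak}.

\emph{(a)} In \emph{(L)} and \emph{(N)}, $\Lambda^{-2}X\to\zeta E_\Pi'(\zeta)e_0$. In \emph{(L)} all parameters may vary. Moreover, after translation in $s$ and dilation by $\ell$, $\Lambda^{-2}X$ converges to $\eps(\partial_\eps,\partial_\xi)E_\Pi$ in $C^1_{loc}$.

\emph{(b)} Fix $\kappa$, $a$ and $\beta$. There are $\mathsf c_0>0$ and $c(\zeta)>0$, independent of $\beta$, such that
\[
\frac{X_s}{\delta\sigma^{1/2}(\ell/b)^{n+1}}\to c(\zeta)\big(\mathsf c-\mathsf c_0\zeta^{4/(d+2)}\big).
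\]
This holds in \emph{(F)} uniformly for $0<\delta\le1$, and in \emph{(L)} and \emph{(N)} for fixed $\delta$.
\end{lem}

\begin{proof}
(a) At each point, either $\varrho\sup|\tau'|\le\sigma/4$, and then $|\tau|\approx\sigma$, or $|\tau|\le C\varrho\sup|\tau'|$. In the second case, for $\varrho\le1$, every term of $h$ with a $\tau$-dependent coefficient is $O_4(\varrho^{d+1})$. It follows that $h=O_4(\omega)$, where
\[
\omega=\omega_0+\omega_1,\qquad\omega_0=\Lambda(\varrho/\ell)^{12},\qquad\omega_1=\min\{b^6\varrho^{d-6}+\varrho^d,\ \varrho^{15}\}.
\]
Put $\mathsf x=\varrho/b$. Since $\ell^2=b^{d+2}$, we have $\Omega_1\le C(\mathsf x^{d-4}+\mathsf x^{d+2})$. Also $2(d-4)>n>d+2$. By \eqref{Lam},
\begin{equation}\label{ints}
\int\Omega_0^2\,dv_p\le C\Lambda^2,\qquad\int\min\{\Omega_1^2,\Omega_1/a\}\,dv_p\le C\min\{\ell^{30},a^{-1}(\ell/b)^n\}=o(\Lambda^2).
\end{equation}
In the variable $x/\ell$, the tensor $h/\Lambda$ converges locally to $2\Pi\,ds^2$. So (a) follows from \eqref{Psi}, \eqref{Abound} or Lemma \ref{exp}, dominated convergence, and Lemma \ref{weyl}.

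(b) Constants may now depend on $a$ and $\beta$. Let a star denote the pull-back by the reflection in $\{s=\xi_s\}$. The same dichotomy gives $h-h^*=O_4(\omega')$, where
\[
\omega'=\omega_0\,\varrho/\sigma+\sigma^{1/2}b^d(\mathsf x^{d-5}+\mathsf x^{d+1}).
\]
In (F), the first term is absent and the second has a factor $\delta$. In (F) and (L), we get $|\A-\A^*|\le C\Omega'$ from \eqref{Abound}.

In (N), subtract the equations for $w$ and $w^*$. By the mean value theorem, the nonlinear terms differ by at most $C(\eta^{1/2}+\|v\|)(\varrho/\eps)^2$ times the rescaled derivatives of order at most two of $w-w^*$ and $h-h^*$. The $L^{2n}$ form of Lemma \ref{weight} and absorption then give $|\hat\A-\hat\A^*|\le C\Omega'$, in the sense of local $L^{2n}$ averages. They also give $|w-w^*|+\varrho|\nabla(w-w^*)|\le C\omega'$.

Since $z_s$ is odd,
\begin{equation}\label{odd}
2X_s=\int\big(\Psi_a(\A)-\Psi_a(\A^*)\big)z_s\,dv_p .
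\end{equation}
The integrand is bounded by $C\min\{1,\Omega\}\Omega'\eps/\varrho$. In (N), replacing $z_s\,dv_p$ by $\hat z_s\,dv_{\hat g}$ adds errors with the same bound, multiplied by $\min\{1,\eta\omega\}$.

By \eqref{ints}, the first term of $\omega'$ contributes $O(\Lambda^2\ell/\sigma)$. This is negligible by \eqref{exps}. Next, $\Omega_0\le C\mathsf x^{14}$, because $\alpha\le C\ell^2$. So the contribution of the second term of $\omega'$ is dominated by
\[
C\sigma^{1/2}(\ell/b)^{n+1}\int_0^\infty\min\{1,\mathsf x^{14}\}(\mathsf x^{d-3}+\mathsf x^{d+3})\,\mathsf x^{-n-1}\frac{d\mathsf x}{\mathsf x}.
\]
This integral converges, since $d+3<n+1<d+11$.

We may therefore pass to the limit in \eqref{odd}, in the variable $(x-\xi)/b$. In this variable
\[
b^{-d}h\to2r^dds^2+\kappa r^{d-4}T,
\]
and $(h-h^*)/(2\delta\sigma^{1/2}b^d)$ tends to the tensor $h^\theta$ with $\beta=r^{d-3}(\mathsf c-r^2)$. The corresponding tensors $\A$ converge to those of the blow-down problem. For the odd part in (N) the convergence is weak in $L^{2n}_{loc}$, which suffices. Each limit is $\zeta^{-2}$ times a tensor independent of $\zeta$.

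The computation in Lemma \ref{drift} applies to the blow-down problem. So the limit in (b) is $\int(\mathsf c-r^2)\,dm_\zeta(r)$, where $m_\zeta$ is a nonzero positive measure with finite mass and finite second moment. The even part of $\A$ is homogeneous of degree $d+2$. Hence, up to a constant factor, $m_\zeta$ is the dilate of $m_1$ by $\zeta^{2/(d+2)}$. Take for $\mathsf c_0$ the mean of $r^2$ with respect to $m_1$.
\end{proof}

\section{Proof of Proposition \ref{nozero}}\label{s5}

For $c_0\in(0,1/2)$ and $\ell=\ell(\tau)$, define the following subsets of $(0,\infty)$:
\[
Z_+(\tau)=[c_0\ell,(1-c_0)\ell],\qquad Z_-(\tau)=\{\eps\ge(1+c_0)\ell\}\cap\big((0,\ell/c_0]\cup[c_0,1/c_0]\big).
\]

\begin{lem}\label{loc}
There is $c_0$ with the following property. Let $\kappa,a\le c_0$, let $\beta$ be admissible, let $\delta$ be small enough, and let $L$ then be large enough. Then every zero of $X$ satisfies
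\[
\xi'=0,\qquad1\le\xi_s\le L-1,\qquad\eps\in Z_+(\tau)\cup Z_-(\tau),\qquad\text{where }\tau=\tau(\xi_s).
\]
If $\tau\le c_0-\tau_0$, then $\eps\in Z_+(\tau)$.
\end{lem}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $c_0,\kappa,a\to0$, in which $L$ is as large as we like. Let $\mathcal U$ be the tube containing the support of $h_0$.

\medskip\noindent{\bf Case 1.} $\eps+\operatorname{dist}(\xi,\mathcal U)\to\infty$.

Identify $(\Sp^n,g_p)$ with the unit sphere by means of $z$. Then $\mathcal U$ converges to a point or an arc $J$ of a circle through the pole, and its volume $\mathsf v$ tends to $0$. On a fixed fraction of $\mathcal U$ we have $|W'(h_0)|\ge c$, and hence $|W'|_{g_p}\ge1$. The operator $\A\mapsto W'$ is bounded on $L^2$ and is of weak type $(1,1)$. Therefore
\[
\M:=\int\Psi_a(\A)\,dv_p\ge c\,\mathsf v .
\]
Away from $J$, the kernel of $h\mapsto\A$ is bounded, so $|\A|\le C\mathsf v$ there. Thus the probability measures $\M^{-1}\Psi_a(\A)dv_p$ converge to a measure on $J$.

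This measure has barycenter $0$, because $X=0$. So $J$ lies in no open hemisphere. It follows that $\xi'=o(\eps)$, that $\eps\to\infty$, and that $J$ corresponds to a nondegenerate interval of values of $y=(s-\xi_s)/\eps$.

We now identify the measure. Take $w_0=-\phi/(n-1)$. Then \eqref{S} gives
\[
S_p(h_0,w_0)=P^{-2}\big(B_{\tau(s)}(x')+e\big)\quad\text{on }\mathcal U,\qquad|e|\le\frac C\eps+\frac C{1+\operatorname{dist}(s,\{0,L\})},
\]
and $S_p(h_0,w_0)=0$ elsewhere. Here $B_\tau$ is the linearized Schouten tensor of $h^{(\tau)}-\frac2{n-1}\phi_\tau dx^2$. It is trace free, and $\int|B_\tau|\,dx'\approx1$. The Calder\'on--Zygmund estimate for $w-w_0$ gives
\[
\int|\A-P^{-2}B_{\tau(s)}1_{\mathcal U}|^q\,dv_p\le C\eps^{2q-n},\qquad q=\tfrac54,\ 2.
\]
Let $\lambda=a\eps^2$. The integral of $\Psi_a$ of the main term is comparable to $a^{-2}\min\{\lambda^2,\lambda\}\eps^{1-n}$. The integral of $\Psi_a$ of the error is of smaller order: use $q=2$ if $\lambda\le1$, and $q=5/4$ if $\lambda>1$. Hence the error may be discarded.

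Since $\tau(s)$ is logarithmic, $B_{\tau(s)}$ is asymptotically independent of $y$ on compact subsets of the interior of $J$. So the limit measure has, on $J$, a density $F(y)$ which is a normalized limit of
\[
(1+y^2)^{-n}\int\Psi\big(\tfrac14\lambda(1+y^2)^2B(x')\big)dx'.
\]
The function $F$ is even and positive. By the last inequality in \eqref{Psi}, $(1+y^2)F$ is strictly decreasing for $y>0$.

The vanishing of $\int z_sF$ forces $J=[-Y,Y]$, with $Y\le\infty$. But
\[
\int_0^y\frac{u^2-1}{(u^2+1)^2}\,du=-\frac y{1+y^2}<0 .
\]
Integrating by parts, we get $\int z_0F<0$. So Case 1 does not occur.

\medskip\noindent{\bf Case 2.} $\operatorname{dist}(\xi,\mathcal U)\le C$ and $\eps\to0$.

By Proposition \ref{blow}(b) and Lemma \ref{class}, \eqref{leak} holds. By Lemma \ref{small}(a), the rescaled fields converge in $C^1_{loc}$ to $\eps\nabla E_\Pi$. Hence $E'_\Pi(\zeta)=0$, and $\zeta\ne1$ by \eqref{Pi}.

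\medskip\noindent{\bf Case 3.} $\operatorname{dist}(\xi,\mathcal U)\le C$ and $\eps\to\eps_\infty\in(0,\infty)$.

After translation in $s$, $h_0$ converges to $2\chi_\infty(s)\phi_\infty(t)ds^2$. Here $\chi_\infty$ is either $1$ or a translate of $\chi(\pm s)$. By \eqref{Abound} and Lemma \ref{weyl}, $X\to\eps\nabla E$ in $C^1_{loc}$, where $E=E[c\chi_\infty^2(t\phi_\infty'')^2]$.

If $\chi_\infty\ne1$, then $\partial_{\xi_s}E$ never vanishes. So the distance from $\xi_s$ to $\{0,L\}$ tends to infinity. Lemma \ref{mono}(i) gives $\xi'\to0$. By \eqref{barrier}, $\eps_\infty\ne\lim\ell$. By \eqref{start}, $\eps_\infty<\ell_0$ if $\tau\to-\tau_0$.

\medskip
In Cases 2 and 3 it remains to show that $\xi'=0$ exactly. The component of $X$ along the curve in Lemma \ref{mono}(i) vanishes at $u=0$, because $h_0$ is invariant under $x'\mapsto-x'$. By the $C^1$ convergence, after normalization it is at most $-cu+o(1)u$ for small $u>0$. Hence $u=0$. So the conclusion of the lemma holds along the sequence, which is a contradiction.
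\end{proof}

We fix $c_0$, and choose the parameters in four steps.

\medskip\noindent{\bf Step 1. The ends.} Let $h^-$ be defined like $h_0$, but with $\tau\equiv-\tau_0$ and $\bar\chi=\chi(s)$. Suppose first that $\delta=0$. Let $\xi'=0$, $\xi_s\ge1$ and $\eps\in Z_+(-\tau_0)$. We have
\[
\partial_s|W'(h^-)|^2=c(\chi^2)'(t\phi_*'')^2+O\big(\kappa(1+s)^{-2}\big)
\]
on the tube. Hence $\partial_{\xi_s}E\ge c\,\xi_s^{-2}$ when $\kappa$ is small.

Also $h^-=O_4(\varrho^4)$ and $h^--(h^-)^*=O_4(\xi_s^{-2}\varrho^6)$. Apply \eqref{odd} with $\Psi_a-\frac12|\cdot|^2$ in place of $\Psi_a$, and use \eqref{Psi}. This gives $|X_s-\eps\partial_{\xi_s}E|\le Ca\,\xi_s^{-2}$. So
\begin{equation}\label{end}
X_s\ge c\,\xi_s^{-2}\qquad\text{when }\delta=0\text{ and }\kappa,a\text{ are small}.
\end{equation}

Define $h^+$ with $\tau\equiv\tau_0$ and $\bar\chi=\chi(-s)$. In the same way, its field satisfies $X_s\le-c\,\xi_s^{-2}$ for $\delta=0$, $\xi'=0$, $\xi_s\le-1$ and $\eps\in Z_-(\tau_0)$. We now fix $\kappa$, small enough also for Lemma \ref{class}.

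\medskip\noindent{\bf Step 2. Choice of $a$ and $\beta$.} We claim that, for small $a$, there is an admissible family with $\mathsf c=\mathsf c_0$ such that
\begin{equation}\label{sign}
\pm\int\beta_\tau\mathcal K(r,\eps)\,dr>0\qquad\forall\ \eps\in Z_\pm(\tau),\ |\tau|\le\tau_0 .
\end{equation}
This condition is convex in $\beta_\tau$. By a partition of unity, it suffices to satisfy it separately for $\tau<0$, for $\tau>0$, and near $\tau=0$.

For $\tau>0$ the set $Z_+$ is empty, and we take $-\chi_1r^{d+1}$.

Near $\tau=0$ we take \eqref{beta}. On $[c_0,1/c_0]$ the sign is correct by continuity from $\tau=0$. For $\eps\approx\ell$ it is correct by Lemma \ref{small}(b), on letting $\delta\to0$.

For $\tau<0$ we use \eqref{lam} and \eqref{ker}. Since $|\A|\le C(\varrho/\eps)^6$ for $\eps\le1/c_0$, we have, as $a\to0$,
\begin{gather*}
\mathcal K(r,\eps)=c\,a\kappa^2r^{e_1}\eps^{e_2}\big(k(r^2/\eps^2)+o(1)\big),\\
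k(u)=\int_\R s^2\Big(c_1-\frac{d\,u}{1+u+s^2}\Big)^2(1+u+s^2)^{4-n}ds .
\end{gather*}
Here $e_1,e_2$ are constants, and the convergence is uniform in $\tau$, in $\eps\le1/c_0$ and in $r\le\min\{\eps,r_0/2\}$. Clearly $k(0)>0$ and $k'(0)<0$. So, for a small fixed $r_1>0$, the function
\[
k(0)-\frac{k(0)}{k(r_1^2)}\,k(r_1^2\ell^2/\eps^2)
\]
is positive for $\eps/\ell\in[c_0,1-c_0]$ and negative for $\eps/\ell\in[1+c_0,\infty]$.

Choose a smooth $\bar\beta$ with compact support in $(0,2r_1)$. We require that $\bar\beta(u)u^{e_1}du$ be weakly close to a unit mass at $0$ minus a mass $k(0)/k(r_1^2)$ at $r_1$. Then $\beta_\tau(r)=\bar\beta(r/\ell)$ satisfies \eqref{sign} for all $\tau<0$, once $a$ is small. This proves the claim. We fix $a$ and $\beta$.

\medskip\noindent{\bf Step 3. Choice of $\delta$.} For small $\delta>0$, the frozen fields satisfy
\begin{equation}\label{frozen}
\pm X_s>0\qquad\text{for }\xi'=0,\ \eps\in Z_\pm(\tau),\ |\tau|\le\tau_0 .
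\end{equation}
Indeed, for $\eps$ below some $\eps_1>0$ this is Lemma \ref{small}(b). For $\eps\ge\eps_1$ it follows from \eqref{sign}, Lemma \ref{drift} and compactness.

Similarly, the fields of $h^\mp$ satisfy $\pm X_s>0$ on the sets considered in Step 1. For large $|\xi_s|$ and small $\delta$, the derivative $\partial_\delta X_s$ has this sign, by \eqref{sign} and continuity; we add this to \eqref{end}. For bounded $|\xi_s|$, \eqref{end} alone suffices. We fix $\delta$.

\medskip\noindent{\bf Step 4. Choice of $L$.} Suppose that $X$ has a zero for a sequence $L\to\infty$, and apply Lemma \ref{loc}.

If $\eps\to0$, then \eqref{leak} holds with $\zeta\ne1$. Lemma \ref{small}(b) then gives $X_s\ne0$.

Otherwise, after translation in $s$, $h_0$ converges to a frozen tensor, to $h^-$, or to $h^+$. The zeros converge to a zero of the limiting field, at a point excluded in Step 3.

Both alternatives are contradictions. Proposition \ref{nozero} is proved.\qed

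\section{Proof of Theorem \ref{main} and Theorem \ref{main}$'$}

Fix the parameters as in Section \ref{s5}. By Appendix B, it suffices to show that \eqref{eq} has no solution conformal to $g_\eta$ when $\eta$ is small. Suppose, on the contrary, that there are solutions $\hat g=e^{2U}g_\eta$ for a sequence $\eta\to0$. We place $o$ at the origin. Constants may now depend on all the fixed parameters.

\medskip\noindent{\bf Step 1. The solutions blow up.} The function $(1+|x|^2)e^U$ extends continuously to $\Sp^n$. Evaluating \eqref{eq} at its maximum, and using ellipticity, we see that the maximum is bounded below by a positive constant.

Suppose that it is also bounded above. By Lemma \ref{local}, $\hat g$ converges to a metric of scalar curvature $n(n-1)$ in the round conformal class. By Obata's theorem \cite{O}, the limit is some $g_p$. Lemma \ref{exp}, with $R=\infty$ and $\omega=\varrho+1$, shows that $\hat\A\to\A_p(h_0)$, with an integrable majorant. Then \eqref{KW} on $\Sp^n$ gives $X(p)=0$. This contradicts Proposition \ref{nozero}.

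So the maximum tends to infinity, and there is a bubble $p_1$ at the maximum point. In one of our two charts, $\xi_1$ is bounded and $e^U\le C/\eps_1$ everywhere. By Lemma \ref{neigh}, either $R_1=\infty$ or $\Hh(0)>0$. So Proposition \ref{blow}(a) and Lemma \ref{class} apply. In the given chart, $p_1$ satisfies \eqref{leak}, and
\begin{equation}\label{first}
|\xi_1|\approx\sigma,\qquad\eps_1\approx\sigma^{N/2},\qquad m_1\le C\Lambda^2\le C\sigma^{4K}\eps_1^{24},\qquad e^U\le C/\eps_1 .
\end{equation}
For the rest of the proof, $\sigma,b,\ell,\Lambda$ refer to $p_1$.

\medskip\noindent{\bf Step 2. There is only one bubble.} Let $\Upsilon=\sigma^2+|x|^2$. The maximum of $\Upsilon e^U$ is at least $c\sigma^2/\eps_1$. So there is a bubble $p_2$ at the maximum point, and
\begin{equation}\label{second}
c\,\eps_1\le\eps_2\le C\eps_1\Upsilon(\xi_2)/\sigma^2 .
\end{equation}
If $\xi_2$ is unbounded, this is to be read in the inverted chart.

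\medskip\noindent{\bf Claim.} $\rho:=|\xi_2|\le C\sigma$.

\medskip
Suppose that $\rho/\sigma\to\infty$. We show that Proposition \ref{blow}(a) applies to $p_2$.

If $\rho\ge c$, we use the inverted chart. There the conformal factor is $|x|^2e^U\le\Upsilon e^U$. It is therefore at most a constant times its value at $\xi_2$. By Lemma \ref{neigh}, $R_2=\infty$ or $\Hh(0)>0$.

If $\rho\to0$, we use the given chart, and we may assume $R_2<\infty$ and $\Hh(0)=0$. The point $x_*$ of Lemma \ref{neigh} has $\eps_*=o(\eps_2)$. By maximality, $\Upsilon(x_*)=o(\rho^2)$. Hence $R_2\approx\rho$.

Next, $\rho/\eps_2\to\infty$ by \eqref{second}, so $\xi_2\notin B_{R_1}(\xi_1)$. Then \eqref{int} gives $\eps_2R_1^2\le C\eps_1\rho^2$. Using \eqref{first} and \eqref{second}, we find
\[
m_2\approx\eta^{-3/2}(\eps_2/\rho)^{n-2}\le C(\eps_2/\eps_1)^{(n-2)/2}m_1\le C(\rho/\sigma)^{n-2}\sigma^{4K}\eps_2^{24}.
\]
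On the other hand, near $o$ we have
\[
\partial_r^{10}(t\phi_{tt})\approx\alpha+r^{-12}\omega_*.
\]
So \eqref{Wsplit} and \eqref{Wmu} give $\mu_2\ge c\,\eps_2^{12}(\alpha+r^{d-12})\ge c\,\eps_2^{12}\rho^{2K}$, where $\alpha$ and $r$ are evaluated at $\xi_2$. Since $4K>n-2$, it follows that $m_2=o(\mu_2^2)$.

In all cases, Proposition \ref{blow}(a) and Lemma \ref{class} show that $\rho\to0$ and $\eps_2\approx\rho^{N/2}$. Then \eqref{second} gives $(\rho/\sigma)^{N/2}\le C(\rho/\sigma)^2$, a contradiction. The claim is proved.

\medskip
By the claim and \eqref{second}, $\Upsilon e^U\le C\sigma^2/\eps_1$ everywhere. Suppose $R_1<\infty$, and let $x_*$ be as in Lemma \ref{neigh}. Then
\[
R_1^2\le C\eps_1\varrho_*^2/\eps_*\le C\eps_1\Upsilon(x_*)e^{U(x_*)}\le C\sigma^2.
\]
So $m_1\ge c(\ell/\sigma)^{n-2}$. This contradicts \eqref{first} and \eqref{exps}. Hence $R_1=\infty$.

\medskip\noindent{\bf Step 3. Conclusion.} We undo the normal form and renormalize $p=p_1$. Then $|v|\le2\nu$ on $\R^n$, so we are in situation (N).

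With the weight $\omega$ from the proof of Lemma \ref{small}, we have
\[
|Y_0h|\le C\min\{1,\omega\},\qquad|\partial_sh|\le C\sigma^{-1}\min\{1,\omega\}.
\]
By \eqref{ints}, $\int|\hat\A|\min\{1,\omega\}\,dv_{\hat g}\le C\Lambda^2$. So \eqref{KW} on $\Sp^n$ gives
\[
X_0=o(\Lambda^2),\qquad X_s=o(\Lambda^2\ell/\sigma).
\]
The first relation and Lemma \ref{small}(a) give $E_\Pi'(\zeta)=0$. Hence $\zeta\ne1$, by \eqref{Pi}. Since $\mathsf c=\mathsf c_0$, Lemma \ref{small}(b) gives
\[
|X_s|\ge c\,\sigma^{1/2}(\ell/b)^{n+1}.
\]
By \eqref{exps}, this contradicts the second relation. Theorems \ref{main} and \ref{main}$'$ are proved.\qed

\section*{Appendix A}

We prove \eqref{Pi}. In \eqref{axis}, substitute $x=1/(1+t)$ and $\Pi''(t)=x^{-4}q(x)$, where $\deg q\le4$. Then $E_\Pi'(1)$ is a positive multiple of
\[
\int_0^1(x_*-x)\,q(x)^2\,x^{n/2-15}(1-x)^{(n+1)/2}dx,\qquad x_*=\frac12+\frac1{4(S+10)},\quad S=n-\frac{29}2.
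\]
Let $J_5$ be the orthogonal polynomial of degree five for this Jacobi weight. Its zeros are simple and lie in $(0,1)$. Let $x_5$ be the largest, and take $q=J_5/(x-x_5)$. By orthogonality, the integral is a positive multiple of $x_*-x_5$. The other four zeros give the numbers $t_i$. So it suffices to show that $x_5>x_*$.

By the three-term recurrence \cite[\S4.5]{Sz}, $x_5-\frac12$ is the largest eigenvalue of a symmetric tridiagonal matrix. Its diagonal entries are $-D_0,\dots,-D_4$, and its off-diagonal entries exceed $B_1,\dots,B_4$, where
\[
D_m=\frac{31S}{4(S+2m)(S+2m+2)},\qquad B_m^2=\frac{m(S+m)\big((S+2m)^2-(31/2)^2\big)}{4(S+2m)^4}.
\]
We test with the vector $(1,3,7,10,8)$, whose squared length is $223$. It is enough to prove
\begin{equation}\tag{A.1}
2(3B_1+21B_2+70B_3+80B_4)>D_0+9D_1+49D_2+100D_3+64D_4+\frac{223}{4(S+10)}.
\end{equation}
For $n=40$ we have $S=25.5$ and, componentwise,
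\[
(B_m)>(0.077,\,0.106,\,0.127,\,0.143),\qquad(D_m)<(0.282,\,0.244,\,0.213,\,0.188,\,0.167).
\]
So the left side of (A.1) exceeds $45.5$, while the right side is less than $44$.

For larger $n$, multiply (A.1) by $\sqrt{S+2}$. Each $(S+2)B_m^2$ is increasing in $S$, and $\sqrt{S+2}/(S+10)$ is decreasing. For $m\le4$ and $S\ge25.5$,
\[
S\frac{d}{dS}\log\big(\sqrt{S+2}\,D_m\big)\le-\frac12+\frac7{S+8}+\frac{10}{S+10}<0 .
\]
Hence (A.1) holds for all $n\ge40$.

\section*{Appendix B}

We first check that $\Psi$ is convex for small $\gamma$. This is clear on bounded sets. For $|B|\ge1$, the Hessian of $\sqrt{1+|B|^2}$ is comparable to $|B|^{-3}$ in the radial direction, and to $|B|^{-1}$ in the orthogonal directions. Write
\[
\frac{\tr B^3}{1+|B|^2}=\frac{\tr B^3}{|B|^2}-\frac{\tr B^3}{|B|^2(1+|B|^2)}.
\]
The first term is homogeneous of degree one. So its Hessian is $O(|B|^{-1})$ and annihilates the radial direction. The Hessian of the second term is $O(|B|^{-3})$. This proves the convexity. The inequalities \eqref{Psi}, and the bound $|\Psi-B\cdot D\Psi|\le C$, follow directly from the formula for $\Psi$.

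Let $\mathring\lambda$ be the trace-free part of $\operatorname{diag}(\lambda)$, and put
\[
V=\Big\{\lambda\in\R^n\ \Big|\ \sum\lambda_i>\frac n2+\psi(\mathring\lambda)\Big\}.
\]
This set is open, convex and symmetric. Its boundary is a real analytic graph, and $\lambda(A_{\hat g})\in\partial V$ is equation \eqref{eq}. An inner normal is $(1,\dots,1)+O(\eta^{1/2})$. On $\partial V$, its product with $\lambda$ is
\[
\frac n2+\psi(\mathring\lambda)-\mathring\lambda\cdot D\psi(\mathring\lambda)=\frac n2+O(\eta^{3/2}).
\]
So \eqref{V} holds for small $\eta$.

Finally, $g=4(1+|x|^2)^{-2}g_\eta$ extends to a smooth metric on $\Sp^n$, and it tends to the round metric in $C^\infty$ as $\eta\to0$. Hence $2\lambda(A_g)\in V$ for small $\eta$, and so $\lambda(A_g)\in\Gamma(V)$.

\begin{thebibliography}{99}
\bibitem{AM} A. Ambrosetti and A. Malchiodi, A multiplicity result for the Yamabe problem on $S^n$, J. Funct. Anal. 168 (1999).
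\bibitem{Be} A. Besse, Einstein Manifolds, Springer, 1987.
\bibitem{B} S. Brendle, Blow-up phenomena for the Yamabe equation, J. Amer. Math. Soc. 21 (2008).
\bibitem{BM} S. Brendle and F.C. Marques, Blow-up phenomena for the Yamabe equation II, J. Differential Geom. 81 (2009).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CGY} S.-Y.A. Chang, M. Gursky and P. Yang, An a priori estimate for a fully nonlinear equation on four-manifolds, J. Anal. Math. 87 (2002).
\bibitem{CGW1} C. Chen, Z. Gao and W. Wu, Existence and optimal compactness for the $\sigma_k$-Yamabe problem, arXiv:2612.29144.
\bibitem{CGW2} C. Chen, Z. Gao and W. Wu, Noncompactness for the $\sigma_k$-Yamabe problem, arXiv:2612.29985.
\bibitem{DLW} B. Deng, H. Lu and J. Wei, Blow-up phenomena for the $\sigma_2$-Yamabe equation, arXiv:2607.11067.
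\bibitem{DLWY} B. Deng, H. Lu, J. Wei and Z. Ye, Compactness for the $\sigma_2$-Yamabe problem in dimensions $5\le n\le26$, arXiv:2612.38872.
\bibitem{GeW} Y. Ge and G. Wang, On a fully nonlinear Yamabe problem, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).
\bibitem{GO} A.R. Gover and B. \O rsted, Universal principles for Kazdan--Warner and Pohozaev--Schoen type identities, arXiv:1010.4614.
\bibitem{GW} P. Guan and G. Wang, A fully nonlinear conformal flow on locally conformally flat manifolds, J. Reine Angew. Math. 557 (2003).
\bibitem{GV} M. Gursky and J. Viaclovsky, Prescribing symmetric functions of the eigenvalues of the Ricci tensor, Ann. of Math. 166 (2007).
\bibitem{KMS} M. Khuri, F.C. Marques and R. Schoen, A compactness theorem for the Yamabe problem, J. Differential Geom. 81 (2009).
\bibitem{LL} A. Li and Y.Y. Li, On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe, Acta Math. 195 (2005).
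\bibitem{LN1} Y.Y. Li and L. Nguyen, A compactness theorem for a fully nonlinear Yamabe problem under a lower Ricci curvature bound, J. Funct. Anal. 266 (2014).
\bibitem{LN2} Y.Y. Li and L. Nguyen, Compactness of the solution set of the fully nonlinear Yamabe problem under a non-vanishing Weyl curvature condition in dimensions $n\ge6$, arXiv:2612.21209.
\bibitem{LZ} Y.Y. Li and M. Zhu, Yamabe type equations on three-dimensional Riemannian manifolds, Commun. Contemp. Math. 1 (1999).
\bibitem{Lo} D. Lovelock, The Einstein tensor and its generalizations, J. Math. Phys. 12 (1971).
\bibitem{O} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971).
\bibitem{S} R. Schoen, On the number of constant scalar curvature metrics in a conformal class, in Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991.
\bibitem{STW} W. Sheng, N.S. Trudinger and X.-J. Wang, The Yamabe problem for higher order curvatures, J. Differential Geom. 77 (2007).
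\bibitem{Sz} G. Szeg\H o, Orthogonal Polynomials, 4th ed., Amer. Math. Soc., 1975.
\bibitem{TW} N.S. Trudinger and X.-J. Wang, The intermediate case of the Yamabe problem for higher order curvatures, Int. Math. Res. Not. (2010).
\end{thebibliography}
\end{document}
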